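# Sharp $L^p$ estimates for the Grushin wave equation in arbitrary dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Grushin operator
$$L=-\Delta_x-|x|^2\Delta_u$$
on $\mathbb R^{d_1}_x\times\mathbb R^{d_2}_u$, and put $d=d_1+d_2$. By the multiplier theorem of Martini and Müller, its wave propagator loses at most $d|1/p-1/2|+\epsilon$ derivatives on $L^p$. The Euclidean bound $(d-1)|1/p-1/2|+\epsilon$ was obtained by Meyer in the plane, for data supported in a strip. We prove this bound for all $d_1,d_2$ and all data. We also settle the endpoint: for $1<p<\infty$, $p\ne2$, one can take $\epsilon=0$ if and only if $d_1\ge2$. The proof combines weights in the second variable with a wave packet expansion in the first.

## 1. Introduction

Let $d_1,d_2\ge1$ and $d=d_1+d_2$. The Grushin operator $L=-\Delta_x-|x|^2\Delta_u$ is nonnegative and essentially self-adjoint on $L^2(\mathbb R^{d_1}\times\mathbb R^{d_2})$. The solutions of the wave equation $(\partial_t^2+L)w=0$ are expressed through the unitary group $e^{it\sqrt L}$.

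Our aim is to determine how many derivatives this group loses on $L^p$. For the Laplacian on $\mathbb R^d$, Miyachi [Mi] and Peral [Pe] showed that the loss is
$$s_p=(d-1)\left|\tfrac1p-\tfrac12\right|,$$
and that the endpoint is attained when $1<p<\infty$. For $L$ we prove the following.

**Theorem 1.** *Let $1\le p\le\infty$ and $s>s_p$. Then*
$$\sup_{t\in\mathbb R}\big\|(1+t^2L)^{-s/2}e^{it\sqrt L}\big\|_{p\to p}<\infty. \tag{1}$$

**Theorem 2.** *Let $1<p<\infty$, $p\ne2$, and $s=s_p$.*

(i) *If $d_1\ge2$, then (1) holds.*

(ii) *If $d_1=1$ and $t\neq0$, then neither $(1+t^2L)^{-s/2}e^{it\sqrt L}$ nor $(1+t^2L)^{-s/2}\cos(t\sqrt L)$ is bounded on $L^p$.*

Estimate (1) fails for $s<s_p$, by a general theorem of Martini, Müller and Nicolussi Golo [MMN, Theorem 1.1(ii)]. Thus for $1<p<\infty$ the two theorems give the exact range of validity of (1). The positive statements remain true with $(1+t^2L)^{-s/2}$ replaced by $m(|t|\sqrt L)$, where $m$ is any symbol of order $-s$. In particular, $\sin(t\sqrt L)/\sqrt L$ is bounded on $L^p$ whenever $|1/p-1/2|<1/(d-1)$.

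The problem goes back to the thesis of Meyer [Me]. He proved the fixed-time estimate of Theorem 1 for $d_1=d_2=1$ and data supported in a strip $|x|\le C$, outlined how the support condition should be removed, and raised the question of higher dimensions. For $d_2=1$, Jotsaroop and Thangavelu [JT] obtained $L^p$ bounds for the solution in the range $|1/p-1/2|<1/(d+1)$. In general dimensions, the best previous result known to us is (1) for $s>d|1/p-1/2|$. It follows from the sharp multiplier estimates of Martini and Sikora [MSi] ($d_1\ge d_2$) and of Martini and Müller [MM1] (all $d_1,d_2$).

The analogue of Theorem 1 was proved on Heisenberg groups by Müller and Stein [MSt], on groups of Heisenberg type, with the endpoint, by Müller and Seeger [MSe], and on Métivier groups by Martini and Müller [MM2]. Transference from a group does not yield Theorem 1, because it gives the dimension of the group in place of $d$. The failure of the endpoint in Theorem 2(ii) has no counterpart in Euclidean space or on groups of Heisenberg type.

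## 2. Structure of the proof

The Fourier transform in $u$ turns $L$ into the family $H_{|\mu|}$, $\mu\in\mathbb R^{d_2}$, where
$$H_r=-\Delta_x+r^2|x|^2\ \ge\ d_1|r|.$$
For a bounded, compactly supported $F$ and $f\in L^2(\mathbb R^{d_1})$, we write
$$F(L)(f\otimes\delta_0)(x,u)=(2\pi)^{-d_2}\int e^{i\mu\cdot u}\,F(H_{|\mu|})f(x)\,d\mu .$$
The integrand vanishes for large $|\mu|$, so $\delta_0$ can be replaced here by a Schwartz function of bounded $L^1$ norm. By translation invariance in $u$, the norm $\|F(L)\|_{1\to1}$ is therefore comparable to $\sup_f\|F(L)(f\otimes\delta_0)\|_1/\|f\|_1$.

We shall use the following weak form of [MM1, Proposition 3]: if $F$ is supported in a compact set $K\subset(0,\infty)$, then
$$\sup_{\lambda>0}\|F(L/\lambda^2)\|_{1\to1}\le C_K\|F\|_{C^d}. \tag{2}$$

For $\lambda\ge1$ and a smooth $\chi$ supported in $[1/2,2]$, put
$$W_{\lambda,\chi}=e^{-i\sqrt L}\chi(\sqrt L/\lambda).$$
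Throughout, implicit constants are uniform for $\chi$ in a bounded subset of $C^\infty$. By an *atom of radius $\rho$* we mean a function $a$ on $\mathbb R^{d_1}$, supported in a ball $B$ of radius $\rho$, with $\int a=0$ and $\|a\|_2\le|B|^{-1/2}$. The positive results follow from an $L^1$ estimate.

**Proposition 3.** *For all $\lambda\ge1$,*
$$\|W_{\lambda,\chi}\|_{1\to1}\lesssim\begin{cases}\lambda^{(d-1)/2}&\text{if }d_1\ge2,\\ \lambda^{(d-1)/2}\log(2\lambda)&\text{if }d_1=1.\end{cases} \tag{3}$$
*Moreover, if $d_1\ge2$ and $a$ is an atom of radius $\rho$, then*
$$\lambda^{-(d-1)/2}\|W_{\lambda,\chi}(a\otimes\delta_0)\|_1\lesssim\min\{\lambda\rho,(\lambda\rho)^{-1/16}\}+\lambda^{-1/16}. \tag{4}$$

Our starting point is the main idea of [MM1]. There the multiplier is truncated dyadically along the spectrum of $-\Delta_u$, and each piece is estimated with a weight depending only on $u$. Since the weight may have any order, the method puts no restriction on $d_2$. For the wave propagator, it shows that the piece where $|\mu|\sim\kappa\lambda$, $\kappa\gg1$, is concentrated where $|u|\lesssim1/\kappa$.

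The weighted $L^2$ estimates of [MM1] lead to the bound $\lambda^{d/2+\epsilon}$, because they do not detect the concentration of the kernel near the wave front. We use the same truncation and a second-layer weight, but in $L^1$, and for one wave packet at a time. The weight reduces the problem to $d_2=1$, at the cost of a factor $\lambda^{(d_2-1)/2}$ which does not depend on $\kappa$. The resulting bound for the $\kappa$-th piece is
$$B_\kappa=\lambda^{(d-1)/2}\kappa^{(1-d_1)/2}.$$
When $d_1=1$ there is no decay in $\kappa$, and this is what the counterexample exploits.

Several other tools are borrowed. The subordination to the Schrödinger group is that of [MSe], where a similar decomposition in $\kappa$ appears. The packets are of Córdoba–Fefferman type [CF], and their exact evolution under a quadratic Hamiltonian is classical (see [Ha]). They allow us to pass through caustics, as the complex phases do in [MM2]. The treatment of atoms is modelled on Seeger, Sogge and Stein [SSS].

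From now on $\phi_0$ is a fixed even smooth function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

## 3. Subordination and second-layer weights

**Lemma 4** (cf. [MSe]). *There is a function $b$, supported in $[1/4,4]$ and bounded in $C^\infty$ uniformly in $\lambda$, such that*
$$G(E)=\lambda^{1/2}\int b(\sigma)\,e^{-i\lambda/(2\sigma)}e^{-i\sigma E/(2\lambda)}\,d\sigma \tag{5}$$
*differs from $e^{-i\sqrt E}\chi(\sqrt E/\lambda)$ on $[0,\infty)$ by a function which is $O(\lambda^{-N})$ for every $N$, together with each of its derivatives. Moreover $|b(1)|=(2\pi)^{-1/2}|\chi(1)|+O(\lambda^{-1})$.*

*Proof.* Put $\chi_1(\tau)=\tau\chi(\tau)$. By Fourier inversion, $e^{-i\sqrt E}\chi(\sqrt E/\lambda)=\int B(\sigma)e^{-i\sigma E/(2\lambda)}d\sigma$, where
$$B(\sigma)=\frac\lambda{2\pi}\int\chi_1(\tau)e^{i\lambda(\sigma\tau^2/2-\tau)}\,d\tau .$$
For $\sigma\notin[1/3,3]$ we have $|\sigma\tau-1|\gtrsim1+|\sigma|$ on the support of $\chi_1$, so $|B(\sigma)|\lesssim_N\lambda^{-N}(1+|\sigma|)^{-N}$. Let $\zeta\in C_c^\infty((1/4,4))$ be equal to $1$ on $[1/3,3]$, and set
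$$b(\sigma)=\lambda^{-1/2}e^{i\lambda/(2\sigma)}\zeta(\sigma)B(\sigma)=\frac{\lambda^{1/2}}{2\pi}\zeta(\sigma)\int\chi_1(t+1/\sigma)e^{i\lambda\sigma t^2/2}\,dt .$$
On the last exponential, $\partial_\sigma$ acts as $(2\sigma)^{-1}t\partial_t$. Hence, after integration by parts, each derivative of $b$ is an integral of the same type. Stationary phase gives the bounds and the value of $|b(1)|$. ∎

For $k\in L^1(\mathbb R)$ with compactly supported Fourier transform, define a radial function on $\mathbb R^{d_2}$ by
$$\mathcal Tk(u)=(2\pi)^{-d_2}\int_{\mathbb R^{d_2}} e^{i\mu\cdot u}\,\frac{\hat k(|\mu|)+\hat k(-|\mu|)}2\,d\mu .$$
The next lemma is the only point of the proof of Proposition 3 where the dimension $d_2$ matters.

**Lemma 5.** *If $\operatorname{supp}\hat k\subseteq[-\Lambda,\Lambda]$, then*
$$\|\mathcal Tk\|_{L^1(\mathbb R^{d_2})}\lesssim\int_{\mathbb R}(1+\Lambda|v|)^{(d_2-1)/2}|k(v)|\,dv .$$

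*Proof.* The Fourier transform of $\mathcal Tk$ is $\int k(v)\cos(v|\mu|)\phi_0(|\mu|/\Lambda)\,dv$. So it is enough to know that the inverse Fourier transform of $\cos(v|\mu|)\phi_0(|\mu|/\Lambda)$ has $L^1$ norm $O((1+\Lambda|v|)^{(d_2-1)/2})$. This is trivial when $d_2=1$ or $\Lambda|v|\le1$. Otherwise we rescale to $v=1$ and sum the classical bounds $O(2^{j(d_2-1)/2})$ for the Euclidean wave kernel at frequency $2^j$ [Mi, Pe, SSS]. ∎

For $h>0$ and $y,\theta\in\mathbb R^{d_1}$, let
$$\Pi^h_{y,\theta}\psi(x)=e^{i\theta\cdot(x-y)/h}\,\psi\big((x-y)/\sqrt h\big).$$
For $\omega\in\mathbb R$, consider the trajectory of the harmonic oscillator and its action:
$$q_t=y\cos t\omega+\theta\,\frac{\sin t\omega}{\omega},\qquad \eta_t=\dot q_t,\qquad S_t=\frac12\int_0^t\big(|\eta_{t'}|^2-\omega^2|q_{t'}|^2\big)\,dt' .$$

**Lemma 6.** *For all $\psi\in\mathcal S(\mathbb R^{d_1})$,*
$$e^{-ithH_{\omega/h}/2}\,\Pi^h_{y,\theta}\psi=e^{iS_t/h}\,\Pi^h_{q_t,\eta_t}\,e^{-itH_\omega/2}\psi .$$

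*Proof.* Put $D=-i\nabla_x$ and $U_t=e^{iS_t/h}\Pi^h_{q_t,\eta_t}$. Since $\dot\eta_t=-\omega^2q_t$,
$$ih\,\partial_tU_t=U_t\Big(\tfrac12|\eta_t|^2+\tfrac12\omega^2|q_t|^2+\sqrt h\,(\eta_t\cdot D+\omega^2q_t\cdot x)\Big),$$
while
$$h^2H_{\omega/h}U_t=U_t\big(|\eta_t+\sqrt hD|^2+\omega^2|q_t+\sqrt hx|^2\big).$$
Thus both sides of the stated identity solve $ih\partial_tw=\frac12h^2H_{\omega/h}w$, and they agree at $t=0$. ∎

## 4. From Schrödinger packets to wave packets

In this section $\kappa\in\{1,2,4,\dots\}$ and $\kappa\le16\lambda$. We set
$$\gamma=\kappa\lambda,\qquad \ell=\gamma^{-1/2}\le1,\qquad \varepsilon=\kappa\ell=(\kappa/\lambda)^{1/2}\le4 .$$
Let $\phi_\kappa=\phi_0$ if $\kappa=1$, and $\phi_\kappa=\phi_0-\phi_0(2\,\cdot)$ if $\kappa\ge2$. With $G$ as in (5), the truncated kernels to be estimated are
$$K_\kappa f(x,u)=(2\pi)^{-d_2}\int e^{i\mu\cdot u}\,\phi_\kappa(|\mu|/\gamma)\,G(H_{|\mu|})f(x)\,d\mu .$$

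Fix $\psi\in\mathcal S(\mathbb R^{d_1})$ with $\psi(0)=1$ and $\hat\psi$ supported in the unit ball. Taking Fourier transforms, one sees that
$$f=(2\pi h)^{-d_1}\int f*\Pi^h_{0,\theta}\psi\;d\theta\qquad(f\in\mathcal S,\ h>0). \tag{6}$$
We insert (6) inside the integral (5), *with $h=\sigma/\gamma$*. The contribution of one packet is then $\mathcal Tk_{y,\theta}$, where $\mathcal T$ acts in the variable $v\in\mathbb R$ and
$$k_{y,\theta}(x,v)=\frac{\lambda^{1/2}}{2\pi}\iint\frac{b(\sigma)\,\phi_\kappa(r/\gamma)}{(2\pi h)^{d_1}}\,e^{irv-i\lambda/(2\sigma)}\Big[e^{-i\sigma H_r/(2\lambda)}\Pi^h_{y,\theta}\psi\Big](x)\,dr\,d\sigma .$$

The Fourier transform of $\Pi^h_{0,\theta}\psi$ is supported in
$$Z_\theta=\{\xi:\ |\xi-\gamma\theta/\sigma|\le2\gamma^{1/2}\ \text{for some }\sigma\in[1/4,4]\}.$$
So in (6) we may replace $f$ by any $f_\theta\in L^1$, depending measurably on $\theta$, such that $\hat f_\theta=\hat f$ on $Z_\theta$. For any such choice, Minkowski's inequality gives
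$$\|K_\kappa f\|_1\le\iint|f_\theta(y)|\,\|\mathcal Tk_{y,\theta}\|_1\,dy\,d\theta. \tag{7}$$

**Proposition 7.** *For all $N$, and all $y,\theta\in\mathbb R^{d_1}$,*
$$\|\mathcal Tk_{y,\theta}\|_1\lesssim_N\lambda^{d_2/2}\gamma^{d_1/2}(1+\kappa|y|)\int_{-9}^9\Big(1+\varepsilon^{-1}\big|\kappa\sqrt{|\theta|^2+\omega^2|y|^2}-1\big|\Big)^{-N}d\omega .$$

*Proof.* We substitute $r=\omega/h$. Then $\sigma H_r/(2\lambda)=\kappa hH_{\omega/h}/2$, so Lemma 6 applies with $t=\kappa$. Write
$$q=q_\kappa,\quad\eta=\eta_\kappa,\quad \psi_\omega=e^{-i\kappa H_\omega/2}\psi,\quad E=|\theta|^2+\omega^2|y|^2,\quad V=\omega\int_0^\kappa|q_t|^2dt .$$
We obtain
$$k_{y,\theta}(x,v)=C\lambda^{1/2}\gamma^{d_1+1}\iint\frac{b(\sigma)\phi_\kappa(\omega/\sigma)}{\sigma^{d_1+1}}\,e^{i\gamma\Psi(\omega)/\sigma}\,\psi_\omega\Big(\frac{x-q}{\ell\sqrt\sigma}\Big)\,d\omega\,d\sigma, \tag{8}$$
where the phase
$$\Psi(\omega)=\omega v-\frac1{2\kappa}+S_\kappa+\eta\cdot(x-q)$$
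does not depend on $\sigma$.

Since $|\eta_t|^2+\omega^2|q_t|^2=E$, we have $S_\kappa=\kappa E/2-\omega V$. Differentiating the integral defining $S_\kappa$ and using $\dot\eta_t=-\omega^2q_t$, we also get $\partial_\omega S_\kappa=\eta\cdot\partial_\omega q-V$. Therefore
$$\Psi=\frac{\kappa^2E-1}{2\kappa}+\omega(v-V)+\eta\cdot(x-q),\qquad \partial_\omega\Psi=v-V+\partial_\omega\eta\cdot(x-q). \tag{9}$$

*Step 1: derivatives in $\omega$.* Let $\Omega=[-9,9]$ if $\kappa=1$, and $\Omega=\{1/16\le|\omega|\le9\}$ if $\kappa\ge2$. Put
$$R=1+\kappa(|y|+|\theta|).$$
For $\omega\in\Omega$ and $|t|\le\kappa$, the $j$-th derivatives in $\omega$ of $\cos t\omega$, $\omega\sin t\omega$ and $\omega^{-1}\sin t\omega$ are $O(\kappa^j)$, for all $j\ge0$. Hence, for $j\ge1$,
$$|\partial_\omega^jq|+|\partial_\omega^j\eta|\lesssim R\kappa^{j-1},\qquad|\partial_\omega^jV|\lesssim R^2\kappa^{j-1}. \tag{10}$$
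Conjugation by $e^{-itH_\omega/2}$ maps $x$ and $D$ to linear combinations of $x$ and $D$ with these same bounded coefficients. So the operators $e^{-itH_\omega/2}$ are equicontinuous on $\mathcal S$. By repeated use of Duhamel's formula
$$\partial_\omega e^{-itH_\omega/2}=-i\omega\int_0^te^{-i(t-t')H_\omega/2}\,|x|^2\,e^{-it'H_\omega/2}\,dt',$$
the functions $\kappa^{-j}\partial_\omega^j\psi_\omega$ are bounded in $\mathcal S$, for each $j$.

*Step 2: localization in $\omega$.* Take $\varrho\in C_c^\infty((-1/32,1/32))$ with integral $1$. In (8) write
$$\omega=\omega_0+\ell\zeta/R,$$
and replace $d\omega$ by $\varrho(\zeta)\,d\zeta\,d\omega_0$. This gives $k_{y,\theta}=\int k^{\omega_0}d\omega_0$. Whenever $k^{\omega_0}\neq0$, both $\omega_0$ and $\omega$ lie in $\Omega$.

Fix $\omega_0$, and let a subscript $0$ denote evaluation at $\omega_0$ (no longer at time zero). Introduce the variable $z=(z',z'')\in\mathbb R^{d_1}\times\mathbb R$ by
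$$x=q_0+\ell z',\qquad v=V_0+\ell Rz''.$$
Since $\kappa\ell/R\le4$, it follows from (10) that
$$\frac{q-q_0}{\ell},\qquad\frac{V-V_0}{\ell R},\qquad\frac{\partial_\omega\eta}{R}$$
are uniformly bounded in $C^\infty$ as functions of $\zeta$. Likewise, each $\zeta$-derivative of $\psi_\omega$ is bounded in $\mathcal S$. By the second identity in (9),
$$\partial_\zeta(\gamma\Psi)=z''-\frac{V-V_0}{\ell R}+\frac{\partial_\omega\eta}R\cdot\Big(z'-\frac{q-q_0}\ell\Big).$$
Thus
$$\gamma\Psi=\gamma\Psi_0+z''\zeta+\alpha(\zeta)+\alpha'(\zeta)\cdot z',$$
with $\alpha,\alpha'$ uniformly bounded in $C^\infty$.

We integrate by parts in $\zeta$, using the factor $e^{iz''\zeta/\sigma}$. The powers of $z'$ that arise are absorbed by the decay of $\psi_\omega$. The result is
$$k^{\omega_0}=\lambda^{1/2}\gamma^{d_1+1}\int e^{i\gamma\Psi_0/\sigma}\mathcal A(\sigma,z)\,d\sigma,\qquad|\partial_\sigma^j\mathcal A|\lesssim_{j,N}(1+|z|)^{-N},$$
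with $\mathcal A$ supported in $1/4\le\sigma\le4$. Next we integrate by parts in $\sigma$ and use the first identity in (9). This yields
$$|k^{\omega_0}|\lesssim_N\lambda^{1/2}\gamma^{d_1+1}\big(1+\ell^{-1}|c+\nu\cdot z|\big)^{-N}(1+|z|)^{-N}, \tag{11}$$
where
$$c=\frac{\kappa^2E_0-1}{2\varepsilon},\qquad\nu=(\eta_0,\,\omega_0R).$$

*Step 3: the weight.* Put
$$P=1+\kappa\sqrt{E_0},\qquad\Gamma=1+\varepsilon^{-1}|\kappa\sqrt{E_0}-1|=1+2|c|/P .$$
Then
$$P\lesssim\Gamma,\qquad R\le(1+\kappa|y|)P,\qquad|\omega_0|R\lesssim P,\qquad|\nu|\lesssim P .$$
The Fourier transform of $k^{\omega_0}$ in $v$ is supported in $[-\Lambda,\Lambda]$, with $\Lambda=4\gamma(|\omega_0|+\ell/R)$. We have $|\omega_0V_0|\le\kappa E_0$, $|V_0|\lesssim|\omega_0|R^2$ and $\ell^{-1}\le4\lambda$. Therefore
$$1+\Lambda|v|\le1+4\gamma\Big(|\omega_0|+\frac\ell R\Big)\big(|V_0|+\ell R|z''|\big)\lesssim\lambda P^2(1+|z|).$$
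Since $dx\,dv=\ell^{d_1+1}R\,dz$, Lemma 5 and (11) give
$$\|\mathcal Tk^{\omega_0}\|_1\lesssim_N\lambda^{d_2/2}\gamma^{d_1+1}\ell^{d_1+1}(1+\kappa|y|)\,\Gamma^{d_2}J_N, \tag{12}$$
where
$$J_N=\int\big(1+\ell^{-1}|c+\nu\cdot z|\big)^{-N}(1+|z|)^{-N}dz .$$

*Step 4: the last integral.* We claim that, for any $N'$ and all sufficiently large $N$,
$$J_N\lesssim\ell\,\Gamma^{-N'}. \tag{13}$$
Since $|\nu|\lesssim P$, we have $\Gamma\lesssim(1+|c+\nu\cdot z|)(1+|z|)$. So any fixed power of $\Gamma^{-1}$ can be taken out of the integral.

If $|\nu|\gtrsim1$, integration in the direction of $\nu$ then gives the factor $\ell$. This covers the case $\kappa\ge2$, where $|\nu|\ge|\omega_0|\ge1/16$. It also covers the case $\kappa=1$, $E_0\ge1/2$, because there $|q_0|\le R$ and so $|\nu|^2\ge E_0$. In the remaining case $\kappa=1$, $E_0<1/2$, we have $\Gamma^{-1}\lesssim\varepsilon=\ell$. This proves (13).

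Finally $\gamma^{d_1+1}\ell^{d_1+2}=\gamma^{d_1/2}$. The proposition follows from (12) and (13) by integration in $\omega_0$. ∎

We now use polar coordinates $\theta=\tau\vartheta/\kappa$, with $\tau>0$ and $|\vartheta|=1$. Put
$$\mathcal E(y,\tau,\vartheta)=\kappa^{-d_1}\tau^{d_1-1}\|\mathcal Tk_{y,\theta}\|_1,$$
so that (7) becomes
$$\|K_\kappa f\|_1\le\iiint|f_\theta(y)|\,\mathcal E(y,\tau,\vartheta)\,d\tau\,d\vartheta\,dy. \tag{14}$$

**Corollary 8.** *Let $B_\kappa=\lambda^{(d-1)/2}\kappa^{(1-d_1)/2}$. Uniformly in $y$, $\vartheta$ and $\tau_0\in(0,1/4]$,*
$$\int_0^\infty(1+\tau)^2\,\mathcal E\,d\tau\lesssim B_\kappa,\qquad\int_0^{\tau_0}\mathcal E\,d\tau\lesssim\tau_0B_\kappa .$$

*Proof.* Note that $\lambda^{d_2/2}\gamma^{d_1/2}\kappa^{-d_1}=B_\kappa/\varepsilon$. Powers of $1+\tau$ are absorbed by the rapid decay in Proposition 7. Put $Y=\kappa|y|$ and
$$g(\tau,\tau')=\Big(1+\varepsilon^{-1}\big|\sqrt{\tau^2+\tau'^2}-1\big|\Big)^{-3}.$$
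It is enough to show that $(1+Y)\iint_{|\omega|\le9}g(\tau,\omega Y)\,d\omega\,d\tau$ is $O(\varepsilon)$, and that it is $O(\tau_0\varepsilon)$ when restricted to $\tau\le\tau_0$.

The function $g$ is symmetric and satisfies
$$\int g(\tau,\tau')\,d\tau\lesssim\varepsilon\quad\text{for }|\tau'|\le\tfrac12 .$$
Indeed, $g\lesssim\varepsilon$ when $|\tau|,|\tau'|\le1/2$, while for $|\tau|\ge1/2\ge|\tau'|$ the $\tau$-derivative of $\sqrt{\tau^2+\tau'^2}$ has modulus at least $1/\sqrt2$. If $Y\le1/18$, both assertions follow at once.

If $Y>1/18$, we substitute $\tau'=\omega Y$, and the factor $(1+Y)/Y$ is bounded. The first assertion then follows by polar coordinates in $(\tau,\tau')$. The second follows by integrating in $\tau'$ first. ∎

## 5. The wave estimates

*Proof of Proposition 3.* Let $\tilde\chi$ be smooth, equal to $1$ on $[1/4,4]$ and supported in $[1/8,8]$. By Lemma 4 and (2), the operator $W_{\lambda,\chi}$ differs from $\tilde\chi(L/\lambda^2)G(L)$ by an operator of norm $O(\lambda^{-1})$ on $L^1$.

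We have $\tilde\chi(H_r/\lambda^2)=0$ for $|r|>8\lambda^2$, and $\sum_{\kappa\le16\lambda}\phi_\kappa(r/(\kappa\lambda))=1$ for $|r|\le8\lambda^2$. Using (2) once more,
$$\|W_{\lambda,\chi}(f\otimes\delta_0)\|_1\lesssim\sum_{\kappa\le16\lambda}\|K_\kappa f\|_1+\lambda^{-1}\|f\|_1. \tag{15}$$
With $f_\theta=f$, (14) and Corollary 8 give
$$\|K_\kappa f\|_1\lesssim B_\kappa\|f\|_1. \tag{16}$$
Summation over the dyadic $\kappa$ proves (3).

Now let $d_1\ge2$, and let $a$ be an atom supported in a ball $B$ of radius $\rho$. By mollification we may assume that $a$ is smooth.

*The case $\lambda\rho\le1$.* If $2^j\le1+\tau<2^{j+1}$, then $Z_\theta$ lies in the ball $|\xi|\le2^{j+4}\lambda$. So for these $\theta$ we may take
$$a_\theta=\phi_0\big(2^{-j-4}|D|/\lambda\big)a .$$
Since $a$ has integral zero, $\|a_\theta\|_1\lesssim2^j\lambda\rho$. By (14) and Corollary 8,
$$\|K_\kappa a\|_1\lesssim\sum_{j\ge0}2^j\lambda\rho\cdot2^{-2j}B_\kappa\lesssim\lambda\rho\,B_\kappa .$$
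Together with (15), this gives (4).

*The case $\lambda\rho>1$.* Put $X=\lambda\min\{\rho,1\}$. It suffices to show that
$$\sum_\kappa\|K_\kappa a\|_1\lesssim\lambda^{(d-1)/2}X^{-1/16}.$$
In view of (16), we may assume that $X\ge2^{32}$. Also by (16), the terms with $\kappa>X^{1/4}$ contribute $O(\lambda^{(d-1)/2}X^{-1/8})$.

Let $\kappa\le X^{1/4}$ and $\tau_0=X^{-1/4}$. For $\tau\le\tau_0$ we take $a_\theta=a$. By Corollary 8, this range contributes $O(X^{-1/4}B_\kappa)$ to (14).

For $\tau>\tau_0$, let $\pi_\vartheta$ be the orthogonal projection onto $\vartheta^\perp$. Since $\gamma^{1/2}\le\lambda X^{-3/8}$, every $\xi\in Z_\theta$ satisfies
$$|\pi_\vartheta\xi|\le2\lambda X^{-3/8},\qquad|\xi|\ge\lambda X^{-1/4}/8 .$$
Hence we may take $a_\theta=\beta_\vartheta(D)a$, where
$$\beta_\vartheta(\xi)=\phi_0\Big(\frac{|\pi_\vartheta\xi|}{2\lambda X^{-3/8}}\Big)\Big(1-\phi_0\Big(\frac{16|\xi|}{\lambda X^{-1/4}}\Big)\Big).$$
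This choice does not depend on $\tau$. By Corollary 8, the range $\tau>\tau_0$ therefore contributes at most $CB_\kappa\int\|\beta_\vartheta(D)a\|_1\,d\vartheta$.

The operator $\beta_\vartheta(D)$ is convolution with a measure whose first absolute moment is $O(X^{3/8}/\lambda)$. Thus
$$\|\beta_\vartheta(D)a\|_{L^1((2B)^c)}\lesssim\frac{X^{3/8}}{\lambda\rho}\le X^{-5/8}.$$
On the other hand, for each $\xi$ the set of $\vartheta$ with $\beta_\vartheta(\xi)\ne0$ has measure $O(X^{-(d_1-1)/8})$. By the Cauchy–Schwarz inequality and Plancherel's theorem,
$$\int\|\beta_\vartheta(D)a\|_{L^1(2B)}\,d\vartheta\lesssim|B|^{1/2}X^{-(d_1-1)/16}\|a\|_2\le X^{-1/16}.$$
Hence $\|K_\kappa a\|_1\lesssim X^{-1/16}B_\kappa$, and we can sum over $\kappa$. ∎

*Proof of Theorems 1 and 2(i).* The operator $L$ is real, and homogeneous under the dilations $(x,u)\mapsto(rx,r^2u)$. By this and by duality, it suffices to consider $m(\sqrt L)e^{-i\sqrt L}$ on $L^p$ for $p\le2$, where $m$ is a symbol of order $-s$.

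For $\tau\ge0$, let $\chi(\tau)=\phi_0(\tau)-\phi_0(2\tau)$ and $\chi_\lambda(\tau)=\lambda^sm(\lambda\tau)\chi(\tau)$. The functions $\chi_\lambda$ are bounded in $C^\infty$, and
$$m(\sqrt L)e^{-i\sqrt L}=m_0(\sqrt L)+\sum_{\lambda=2,4,\dots}\lambda^{-s}W_{\lambda,\chi_\lambda},\qquad m_0(\tau)=e^{-i\tau}m(\tau)\phi_0(\tau).$$

The first term is bounded on $L^1$ and on $L^2$. Indeed, $e^{-L}$ is a contraction on $L^1$. The function $m_0(\tau)-m(0)e^{-\tau^2}$ vanishes at $0$ and decays rapidly, so by (2) its dyadic piece at scale $2^j$ gives an operator of norm $O(2^{-|j|})$ on $L^1$.

Interpolating (3) with the trivial $L^2$ bound, we get $\|W_{\lambda,\chi_\lambda}\|_{p\to p}\lesssim\lambda^{s_p}\log(2\lambda)$. This proves Theorem 1.

Suppose now that $d_1\ge2$, $1<p<2$ and $s=s_p$. For any $\lambda_1$, consider the finite sum
$$T_z=\sum_{2\le\lambda\le\lambda_1}\lambda^{-z(d-1)/2}\,W_{\lambda,\chi_\lambda}.$$
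All the bounds below are independent of $\lambda_1$ and of $\operatorname{Im}z$. If $\operatorname{Re}z=0$, then $T_z$ is bounded on $L^2$ by the spectral theorem.

If $\operatorname{Re}z=1$, summing (4) gives $\|T_z(a\otimes\delta_0)\|_1\lesssim1$ for every atom $a$. Since $T_z$ is bounded on $L^1$, the atomic decomposition of the Hardy space yields $\|T_z(f\otimes\delta_0)\|_1\lesssim\|f\|_{H^1(\mathbb R^{d_1})}$. By translation invariance in $u$, it follows that
$$T_z:L^1\big(\mathbb R^{d_2};H^1(\mathbb R^{d_1})\big)\to L^1(\mathbb R^d)$$
is bounded.

Let $\alpha=2/p-1$. Then $[L^2(\mathbb R^{d_1}),H^1(\mathbb R^{d_1})]_\alpha=L^p(\mathbb R^{d_1})$ by [FS]. By the interpolation theorem for Bochner spaces [BL, Theorem 5.1.2],
$$\big[L^2(\mathbb R^{d_2};L^2),\,L^1(\mathbb R^{d_2};H^1)\big]_\alpha=L^p(\mathbb R^d).$$
Hence $T_\alpha$ is bounded on $L^p$. Since $\alpha(d-1)/2=s_p$, the result follows on letting $\lambda_1\to\infty$. ∎

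## 6. Failure of the endpoint estimate

Let $d_1=1$, $1<p<2$, $s=s_p=d_2(1/p-1/2)$, and
$$T=(1+L)^{-s/2}\cos\sqrt L .$$
We construct arbitrarily many functions with the same modulus, whose images under $T$ are large on disjoint sets.

Fix $g\in C_c^\infty((1/2,4))$ equal to $1$ on $[1,2]$. For $\gamma\ge1$, let
$$f(x,u)=(2\pi)^{-d_2}\int g(|\mu|/\gamma)\,e^{-|\mu|x^2/2}e^{i\mu\cdot u}\,d\mu .$$
This has the form $\gamma^{d_2}\Phi(\gamma^{1/2}x,\gamma u)$ for a fixed Schwartz function $\Phi$. Hence
$$\|f\|_p=C\gamma^{d_2-d_2/p-1/(2p)}. \tag{17}$$
For $\kappa\ge8$, put
$$\lambda=\gamma/\kappa,\qquad f_\kappa=e^{i\lambda x}f,\qquad A_\kappa=\{u:\ 3/10\le\kappa|u|\le2/5\}.$$

**Proposition 9.** *There is a constant $c>0$ such that, for every $\kappa\ge8$,*
$$\liminf_{\gamma\to\infty}\frac{\|Tf_\kappa\|_{L^p(\mathbb R\times A_\kappa)}}{\|f\|_p}\ge c .$$

*Proof.* Error terms in this proof may depend on $\kappa$. The constants denoted by $c$ and $C$ do not.

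*Step 1: reduction to a Gaussian integral.* We have $e^{-i\lambda x}(H_r-\lambda^2)e^{i\lambda x}=2\lambda D+H_r$. Applying powers of this operator to $e^{-rx^2/2}$ with $r\sim\gamma$, we find
$$\|(L-\lambda^2)^Nf_\kappa\|_2=O(\lambda^{3N/2}\|f\|_2).$$
So, if $\chi$ is real, supported in $[1/2,2]$ and equal to $1$ near $1$, then $f_\kappa-\chi(\sqrt L/\lambda)f_\kappa$ is $O(\lambda^{-N})$ in $L^2$ for every $N$.

Apply Lemma 4 to $(\lambda^{-2}+\tau^2)^{-s/2}\chi(\tau)$, and take the real part of the resulting function $G$. This gives
$$Tf_\kappa=\lambda^{-s}\tilde G(L)f_\kappa+O_{L^2}(\lambda^{-N}). \tag{18}$$
Here $\tilde G$ is given by (5) with $b$ replaced by $\tilde b(\sigma)=\frac12\big(b(\sigma)+\overline{b(-\sigma)}\big)$, and $|\tilde b(1)|\ge c$ for large $\lambda$.

Put $\beta=r/\lambda$ and $w=\sigma\beta$. Lemma 6, with $h=1/r$, $\omega=1$, $y=0$, $\theta=1/\beta$ and $t=w$, shows that
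$$e^{-i\sigma H_r/(2\lambda)}\big(e^{i\lambda x-rx^2/2}\big)=e^{-iw/2}\exp\Big(i\lambda\Big[x\cos w-\frac{\sin2w}{4\beta}+\frac{i\beta}2\Big(x-\frac{\sin w}\beta\Big)^2\Big]\Big).$$

*Step 2: a test function.* Let
$$U(w)=\frac1{2w}-\frac{\sin2w}{4w^2}.$$
Then $U(2\kappa)<3/(10\kappa)$ and $U(\kappa)>2/(5\kappa)$. So for $u\in A_\kappa$ there is a smallest $w_0\in[\kappa,2\kappa]$ with $U(w_0)=|u|$. Apart from finitely many values of $|u|$, which we discard, we have $\sin w_0\ne0$. Define
$$x_0=\frac{\sin w_0}{w_0},\qquad\varphi_u(x)=e^{-i\lambda x\cos w_0-\lambda w_0(x-x_0)^2/2},\qquad I(u)=\int\tilde G(L)f_\kappa(x,u)\,\varphi_u(x)\,dx .$$

We use polar coordinates in $\mu$. Recall that the Fourier transform of the surface measure on the unit sphere of $\mathbb R^{d_2}$, evaluated at $ru$, equals
$$\sum_\pm e^{\pm ir|u|}(r|u|)^{-(d_2-1)/2}c_\pm(r|u|)$$
for $r|u|\ge1$, where $c_\pm$ are symbols of order $0$ with nonzero limits at infinity. Since $dr\,d\sigma=\lambda\beta^{-1}d\beta\,dw$, we obtain
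$$I(u)=\lambda^{3/2}\gamma^{d_2-1}\lambda^{-(d_2-1)/2}\kappa^{-1}\sum_\pm\iiint\mathcal A_\pm(\beta,w)\,e^{i\lambda\Theta_\pm}\,dx\,d\beta\,dw, \tag{19}$$
with
$$\Theta_\pm=\beta\Big(\pm|u|-\frac1{2w}\Big)+x(\cos w-\cos w_0)-\frac{\sin2w}{4\beta}+\frac{i\beta}2\Big(x-\frac{\sin w}\beta\Big)^2+\frac{iw_0}2(x-x_0)^2 .$$
For fixed $\kappa$ and $u$, the amplitudes $\mathcal A_\pm$ remain in a bounded subset of $C_c^\infty(\{\beta>0,\ w\ne0\})$ as $\lambda\to\infty$.

At $\beta=w=w_0$ we have $\sigma=1$, $\gamma\le r\le2\gamma$ and $r|u|\sim\lambda$. Hence $|\mathcal A_+(w_0,w_0)|\ge c$ for large $\lambda$. The region $|x-x_0|\ge1$ contributes an exponentially small amount to (19).

*Step 3: stationary phase.* We look for critical points at which $\operatorname{Im}\Theta_\pm=0$, that is, at which $x=x_0=\beta^{-1}\sin w$. At such points,
$$\partial_x\Theta_\pm=\cos w-\cos w_0,\qquad\partial_w\Theta_\pm=\frac\beta{2w^2}-\frac1{2\beta},\qquad\partial_\beta\Theta_\pm=\pm|u|-\frac1{2w}+\frac{\sin2w}{4\beta^2}.$$
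If the first two derivatives vanish, then $|\sin w|=|\sin w_0|\ne0$ and $\beta=|w|$. The condition $\beta^{-1}\sin w=x_0$ then forces $\beta=w=w_0$. At this point $\partial_\beta\Theta_\pm=\pm|u|-U(w_0)$. So $\Theta_-$ has no such critical point, and $\Theta_+$ has exactly one.

Write $\mathsf s=\sin w_0$ and $\mathsf c=\cos w_0$, and make the substitution $(dx,d\beta,dw)=(X/w_0,\,w_0Y,\,Z)$, which has determinant $1$. The Hessian form of $w_0\Theta_+$ at the critical point becomes
$$-2\mathsf sXZ-\mathsf{sc}\,Y^2+2\mathsf c^2YZ+(\mathsf{sc}-w_0^{-1})Z^2+i\big[(X+\mathsf sY-\mathsf cZ)^2+X^2\big].$$
Its coefficients are bounded, so $|\det\Theta_+''|\le C\kappa^{-3}$.

The form is also nondegenerate. Its imaginary part is positive semidefinite, so a null vector must be annihilated by the real and imaginary parts separately. The imaginary part gives $X=0$ and $\mathsf sY=\mathsf cZ$. The first row of the real part gives $\mathsf sZ=0$. Since $\mathsf s\ne0$, the vector vanishes.

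By stationary phase for complex phases [Hö, Theorems 7.7.1 and 7.7.5], the sum of the integrals in (19) has modulus at least $c\lambda^{-3/2}\kappa^{3/2}$ for large $\lambda$. Thus, for almost every $u\in A_\kappa$,
$$\liminf_{\gamma\to\infty}\ \gamma^{1/2-d_2}\lambda^{d_2/2}|I(u)|\ge c .$$

*Step 4: conclusion.* By Fatou's lemma, for large $\gamma$,
$$\|I\|_{L^p(A_\kappa)}\ge c\,\gamma^{d_2-1/2}\lambda^{-d_2/2}\kappa^{-d_2/p}.$$
We have $\|\varphi_u\|_{p'}\le C\gamma^{-1/2+1/(2p)}$. The error in (18), once tested against $\varphi_u$, is $O(\lambda^{-N})$ in $L^2(A_\kappa)$, and hence in $L^p(A_\kappa)$. So Hölder's inequality in $x$ gives, for large $\gamma$,
$$\|Tf_\kappa\|_{L^p(\mathbb R\times A_\kappa)}\ge c\,\lambda^{-s-d_2/2}\,\gamma^{d_2-1/(2p)}\kappa^{-d_2/p}=c\,\gamma^{d_2-d_2/p-1/(2p)}.$$
The conclusion follows from (17). ∎

*Proof of Theorem 2(ii).* By dilation and duality we may assume that $t=1$ and $p<2$. If $(1+L)^{-s/2}e^{i\sqrt L}$ were bounded on $L^p$, then so would be its complex conjugate, and hence $T$. It is therefore enough to show that $T$ is unbounded.

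Suppose that it is bounded. Let $\kappa$ range over the $J$ values $2^3,\dots,2^{J+2}$. The sets $A_\kappa$ are disjoint, and for large $\gamma$ we have
$$\|Tf_\kappa\|_{L^p(\mathbb R\times A_\kappa)}\ge\tfrac c2\|f\|_p$$
for all these $\kappa$. Let $\epsilon_\kappa$ be independent random signs. Since $|f_\kappa|=|f|$ and $p\le2$,
$$\mathbb E\Big\|\sum_\kappa\epsilon_\kappa f_\kappa\Big\|_p^p\le J^{p/2}\|f\|_p^p .$$
On the other hand, on $\mathbb R\times A_\kappa$ we may average over all the signs other than $\epsilon_\kappa$. By Jensen's inequality,
$$\mathbb E\Big\|\sum_\kappa\epsilon_\kappa Tf_\kappa\Big\|_p^p\ge\sum_\kappa\|Tf_\kappa\|_{L^p(\mathbb R\times A_\kappa)}^p\ge J\,(c/2)^p\|f\|_p^p .$$
Hence $\|T\|_{p\to p}\ge\frac c2J^{1/p-1/2}$ for every $J$, which is impossible. ∎

## References

[BL] J. Bergh and J. Löfström, *Interpolation spaces. An introduction*, Springer, 1976.

[CF] A. Córdoba and C. Fefferman, Wave packets and Fourier integral operators, *Comm. Partial Differential Equations* 3 (1978).

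[FS] C. Fefferman and E. M. Stein, $H^p$ spaces of several variables, *Acta Math.* 129 (1972).

[Ha] G. A. Hagedorn, Semiclassical quantum mechanics. I, *Comm. Math. Phys.* 71 (1980).

[Hö] L. Hörmander, *The analysis of linear partial differential operators I*, Springer, 1983.

[JT] K. Jotsaroop and S. Thangavelu, $L^p$ estimates for the wave equation associated to the Grushin operator, arXiv:1202.2271.

[MM1] A. Martini and D. Müller, A sharp multiplier theorem for Grushin operators in arbitrary dimensions, *Rev. Mat. Iberoam.* 30 (2014).

[MM2] A. Martini and D. Müller, An FIO-based approach to $L^p$-bounds for the wave equation on 2-step Carnot groups: the case of Métivier groups, arXiv:2406.04315.

[MMN] A. Martini, D. Müller and S. Nicolussi Golo, Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type, arXiv:1812.02671.

[MSi] A. Martini and A. Sikora, Weighted Plancherel estimates and sharp spectral multipliers for the Grushin operators, *Math. Res. Lett.* 19 (2012).

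[Me] R. Meyer, *$L^p$-estimates for the wave equation associated to the Grušin operator*, Dissertation, Kiel, 2006, arXiv:0709.2188.

[Mi] A. Miyachi, On some estimates for the wave equation in $L^p$ and $H^p$, *J. Fac. Sci. Univ. Tokyo Sect. IA Math.* 27 (1980).

[MSe] D. Müller and A. Seeger, Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type, *Anal. PDE* 8 (2015).

[MSt] D. Müller and E. M. Stein, $L^p$-estimates for the wave equation on the Heisenberg group, *Rev. Mat. Iberoam.* 15 (1999).

[Pe] J. C. Peral, $L^p$ estimates for the wave equation, *J. Funct. Anal.* 36 (1980).

[SSS] A. Seeger, C. D. Sogge and E. M. Stein, Regularity properties of Fourier integral operators, *Ann. of Math.* 134 (1991).
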